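\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[On a question of Franks]{On a question of Franks about linking numbers of periodic orbits of planar homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer a question of J. Franks in the affirmative: if an orientation preserving homeomorphism of the plane has an orbit of least period $q>1$, then it has a fixed point whose linking number with that orbit is nonzero modulo $q$. More generally, an ergodic measure with compact support disjoint from the fixed point set has nonintegral rotation number about some fixed point, and on the sphere we bound the distance to the integers sharply from below. We pass to an area preserving model by lifting to the universal cover of the complement of the orbit, and then apply spectral invariants to area forms concentrated near the orbit. It follows that in the covering argument of Brown and Boro\'nski for the Cartwright-Littlewood theorem it is enough to delete one fixed point. We also obtain a counterpart for orbits of odd period of orientation reversing homeomorphisms.
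\end{abstract}

\maketitle

\section{Introduction}
By a theorem of Brouwer, an orientation preserving homeomorphism $h:\R^2\to\R^2$ with a periodic orbit has a fixed point. One expects the orbit to turn around some fixed point, and this can be measured as follows. Let $\Or$ be an orbit of least period $q>1$ and let $a$ be a fixed point. Lift $h$ to a homeomorphism $\tilde h$ of the universal cover of the annulus $\R^2\setminus\{a\}$, and let $T$ be the positive generator of the deck group. There is an integer $p$ such that $\tilde h^q=T^p$ over $\Or$. Another choice of the lift changes $p$ by a multiple of $q$, and the class of $p$ in $\Z/q\Z$ is the {\itshape linking number} of $\Or$ and $a$. In the late 1980s J. Franks raised the following problem (see \cite{Br2}, \cite{BK}, \cite{Gu}).
\vspace{0.25cm}

\noindent
{\bfseries Franks' question.} {\itshape Is there always a fixed point whose linking number with $\Or$ is nonzero in $\Z/q\Z$?}
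\vspace{0.25cm}

M. Brown \cite{Br2} gave a positive answer for $q=2$, and J. Guaschi \cite{Gu}, using the Burau representation, for $q\le4$. C. Bonatti and B. Kolev \cite{BK} gave one for all periods when $h-\operatorname{id}$ is a contraction. To our knowledge the general case has remained open. The two closest results that hold for all periods are the following.
\vspace{0.25cm}

\noindent
{\bfseries Theorem A.} {\itshape (Gambaudo \cite{Ga}, Kolev \cite{Ko}) If $h$ is a diffeomorphism, then there is a fixed point $a$ such that no Jordan curve surrounding $\Or$ but not $a$ is isotopic to its image in $\R^2\setminus(\Or\cup\{a\})$.}
\vspace{0.25cm}

\noindent
{\bfseries Theorem B.} {\itshape (Le Calvez \cite{LC}) Let $(h_t)$ be an isotopy from the identity to $h$, extended by $h_{t+1}=h_t\circ h$, and let $x\in\Or$. There is a fixed point $a$ such that the loop $h_t(x)-h_t(a)$, $0\le t\le q$, has nonzero winding number about $0$.}
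\vspace{0.25cm}

Theorem A was extended to bounded orbits of homeomorphisms by J.~P.~Boro\'nski \cite{Bo2}. It gives no homological information. The integer in Theorem B reduces modulo $q$ to the linking number, but it may be a nonzero multiple of $q$ (Example \ref{twist}).

We also recall a result whose proof uses the same kind of lifts as Franks' question. A plane continuum is {\itshape acyclic} if its complement is connected.
\vspace{0.25cm}

\noindent
{\bfseries Theorem C.} {\itshape (Boro\'nski \cite{Bo}) Suppose $C$ is a continuum and $h^{-1}(C)\cup C$ is acyclic. If $C$ contains a forward or a backward orbit of $h$, then it contains a fixed point.}
\vspace{0.25cm}

The case $h(C)=C$ is the Cartwright-Littlewood theorem. Following Brown \cite{Br1}, Boro\'nski deletes the whole set $\Fix(h)$ and passes to the universal cover of a complementary domain. There no lift of $h$ has a bounded orbit, whereas a continuum $C$ missing $\Fix(h)$ would produce one. Now the linking number of $\Or$ and $a$ is nonzero exactly when no lift of $h$ to the universal cover of $\R^2\setminus\{a\}$ has a bounded orbit over $\Or$. So Franks' question asks whether a single well chosen fixed point can replace $\Fix(h)$ in this argument. We shall show that it can.

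\begin{theorem}\label{main1}
Let $h:\R^2\to\R^2$ be an orientation preserving homeomorphism and let $\Or$ be an orbit of least period $q>1$. Then $h$ has a fixed point whose linking number with $\Or$ is nonzero modulo $q$.
\end{theorem}

This is a special case of a quantitative statement, which is most natural on the sphere. A set $U$ is {\itshape free} if $h(U)\cap U=\emptyset$. We write $\rho(\mu;a,b)\in\R/\Z$ for the rotation number of an invariant measure $\mu$ in the annulus $\Sp\setminus\{a,b\}$, and $\|t\|$ for the distance from $t$ to the integers.

\begin{theorem}\label{main2}
Let $h:\Sp\to\Sp$ be an orientation preserving homeomorphism and let $\mu$ be an ergodic invariant probability measure whose support contains no fixed point. If $U$ is a connected open free set with $\mu(U)>0$, then there are distinct fixed points $a,b$ such that
\[ \|\rho(\mu;a,b)\|\ge\mu(U). \]
\end{theorem}

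No regularity and no preservation of area are assumed. Rigid rotations show that the bound is sharp. From Theorem \ref{main2} we get a form of Theorem C in which the fixed point depends only on a minimal set in $C$.

\begin{corollary}\label{main3}
Let $h:\R^2\to\R^2$ be an orientation preserving homeomorphism and let $M$ be a compact minimal set that is not a fixed point. There is a fixed point $a$ such that:
\begin{enumerate}
\item no lift of $h$ to the universal cover of $\R^2\setminus\{a\}$ has a bounded forward or backward orbit over $M$;
\item $a$ lies in every continuum $C\supseteq M$ for which $h^{-1}(C)\cup C$ is acyclic.
\end{enumerate}
\end{corollary}

Part (1) is the new assertion. Part (2) follows from it by the argument of \cite{Bo}; compare also \cite{Bo2}.

When orientation is reversed, orbits of period $2$ take over the role of fixed points. M. Bonino \cite{Bon} proved that every orbit of period at least $3$ is linked with such an orbit, in a sense analogous to Theorem A. For odd periods we obtain a nonzero linking number.

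\begin{corollary}\label{main4}
Let $g:\Sp\to\Sp$ be an orientation reversing homeomorphism with an orbit $\Or$ of odd least period $q>1$. There is an orbit $\{a,g(a)\}$ of least period $2$ such that the rotation number of $\Or$ under $g^2$ in $\Sp\setminus\{a,g(a)\}$ is not an integer.
\end{corollary}

In the last section we give examples that limit possible improvements.

\section{Preliminaries}
We identify $\Sp$ with $\mathbb{C}\cup\{\infty\}$ and denote by $\omega$ the round area form of total area $1$. Unless stated otherwise, homeomorphisms preserve orientation.

\subsection*{Rotation numbers} Let $a\ne b$ be fixed points of $h:\Sp\to\Sp$ and let $m$ be a M\"obius map with $m(a)=0$ and $m(b)=\infty$. Then $z\mapsto m^{-1}(e^{2\pi iz})$ is the universal covering of $\Sp\setminus\{a,b\}$. For a lift $\tilde h$, the {\itshape displacement} $\operatorname{Re}(\tilde h(z)-z)$ descends to the annulus, where it is a continuous branch of $\frac1{2\pi}\arg(m\circ h/m)$. Its integral with respect to an invariant probability measure $\mu$, compactly supported in the annulus, is $\rho(\mu;a,b)\in\R/\Z$. We put $\rho(\mu;a,a)=0$. The product of M\"obius maps for the pairs $(a,b)$ and $(b,c)$ is one for $(a,c)$, and two branches of an argument on a connected set differ by a constant. Hence
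\begin{equation}\label{add}
\rho(\mu;a,c)=\rho(\mu;a,b)+\rho(\mu;b,c).
\end{equation}

For an orbit $\Or$ of least period $q>1$ there is a homological description. The winding numbers of a cycle $\gamma$ in $\Sp\setminus\Or$ about the points of $\Or$ are defined up to a common additive integer, so their sum $\lambda(\gamma)$ is well defined in $\Z/q\Z$. For fixed points $a,b$ set
\[ L_h(a,b)=\lambda\big(h(\alpha)-\alpha\big), \]
where $\alpha$ is a path from $a$ to $b$ in $\Sp\setminus\Or$. Since $\lambda(h(\gamma))=\lambda(\gamma)$, this does not depend on $\alpha$, and $L_h$ is additive as in \eqref{add}. If $\mu_\Or$ is the uniform measure on $\Or$ then, with a sign that depends only on conventions,
\begin{equation}\label{hom}
\rho(\mu_\Or;a,b)=\pm L_h(a,b)/q .
\end{equation}
Indeed, take $\alpha$ simple and number consecutively the strips into which its lifts cut the cover. If $N(z)$ is the number of the strip containing $z$, then $N-N\circ\tilde h^{-1}$ descends to a winding number function of $\pm(h(\alpha)-\alpha)$. Its sum over $\Or$ telescopes to the integer $p$ of the introduction.

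We shall also use the following stability. If $h'$ is uniformly close to $h$ and agrees with it on $\Or$, and $a',b'\in\Fix(h')$ are close to $a,b$, then $L_{h'}(a',b')=L_h(a,b)$. This holds because the two defining loops can be taken uniformly close.

\subsection*{Thurston normal form} Suppose $h(\infty)=\infty$ and put $X=\Or\cup\{\infty\}$. We need the Nielsen-Thurston classification \cite{Th}, \cite{FLP} in the following form. After conjugating $h$ by a homeomorphism that fixes $\infty$, one can find:
\begin{enumerate}
\item[(T1)] an area preserving homeomorphism $\phi_0$ fixing $\infty$, with an orbit $z_1,\dots,z_r$ of least period $r\ge2$, which has finite order or is pseudo-Anosov relative to $X_0=\{z_1,\dots,z_r,\infty\}$;
\item[(T2)] open disks $V_i\ni z_i$ whose closures are pairwise disjoint and free for $\phi_0$, and closed disks $\Delta_i\subset V_i$ around $z_i$, each meeting $\Or$, whose interiors cover $\Or$;
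\item[(T3)] a homeomorphism $\kappa$, compactly supported in $V=\bigcup V_i$, such that $\phi=\phi_0\circ\kappa$ permutes the $\Delta_i$ cyclically and is isotopic to $h$ relative to $X$.
\end{enumerate}
To get this form, take the disks bounded by the outermost curves of a complete reducing system, as seen from $\infty$. If there are no reducing curves, take small disks around the points of $\Or$. As $\Or$ is a single orbit, these disks cover $\Or$ and are permuted cyclically. There are at least two of them, because no reducing curve is parallel to $\infty$. Replacing them by marked points gives the class of $\phi_0$. Its normal form preserves a nonatomic measure of full support, which may be taken to be the area by the Oxtoby-Ulam theorem \cite{OU}. A further conjugation of $h$ makes the disks as small as we wish, and $\kappa$ records what happens in and near them. Note that $\Fix(\phi)=\Fix(\phi_0)$, since the $V_i$ are free.

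We also recall a standard property of normal forms (see \cite{FLP}, \cite{By}). A {\itshape cusp} of the universal cover of a punctured sphere is the germ of a component of the preimage of a small punctured disk.
\begin{enumerate}
\item[(T4)] Every fixed point $a\ne\infty$ of $\phi_0$ is isolated and has nonzero index. A lift of $\phi_0$ to the universal cover of $\Sp\setminus X_0$ that fixes a point over $a$ fixes no other point and no cusp.
\end{enumerate}
In the finite order case such a lift is conjugate to a rotation of the hyperbolic plane. In the pseudo-Anosov case a second fixed point, or a fixed cusp, would give an invariant geodesic of finite positive length in the completed singular flat metric. This is impossible, since one transverse measure is stretched and the other contracted.

\subsection*{Spectral invariants} Let $\Omega$ be any area form on $\Sp$ of total area $1$. A Hamiltonian $H:[0,1]\times\Sp\to\R$ generates an isotopy $\varphi_H^t$, and every diffeomorphism preserving $\Omega$ is of the form $f=\varphi_H^1$. The isotopy $\varphi^t_H\circ\varphi^t_K$ is generated by
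\[ (H\#K)(t,x)=H(t,x)+K\big(t,(\varphi_H^t)^{-1}(x)\big). \]
The {\itshape actions} of a fixed point $a$ of $f$ are the numbers $\int_0^1H(t,\varphi_H^t(a))\,dt-\int_u\Omega$, where $u$ is a disk spanning the loop $\varphi_H^t(a)$. They form a class $\mathcal{A}_H(a)\in\R/\Z$. By Stokes' theorem,
\begin{equation}\label{flux}
\mathcal{A}_H(a)-\mathcal{A}_H(b)=\pm\int_\Gamma\Omega \pmod 1,
\end{equation}
where $\alpha$ is a smooth path from $a$ to $b$ and $\Gamma$ is a $2$-chain with boundary $f(\alpha)-\alpha$. The set $\Spec(H)\subset\R$ of all actions is closed and has measure zero.

Floer theory assigns to $H$ two real numbers $c_+(H)$ and $c_-(H)$, the spectral invariants of the fundamental class and of the class of a point. We use only the following properties (see \cite{Oh}, \cite{EP}, \cite[Section 12.4]{MS}).
\begin{enumerate}
\item[(S1)] $c_\pm(H)\in\Spec(H)$.
\item[(S2)] $|c_\pm(H)-c_\pm(K)|\le\max|H-K|$.
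\item[(S3)] $c_-(H\#K)\le c_+(H)+c_-(K)$ and $c_+(H\#K)\le c_-(H)+c_-(K)+1$.
\item[(S4)] If $K$ is autonomous and $C^2$-small, then $c_-(K)=\min K$.
\end{enumerate}
Both inequalities in (S3) are instances of the triangle inequality. The second comes from the quantum product of two point classes, which is the fundamental class weighted by a sphere of area $1$.

\section{Proofs of the main results}
We delete an invariant set and study one particular lift to the universal cover of the complement (compare \cite{Br1} and \cite{Bo}). Here the deleted set is $X$. This is the Nielsen-theoretic use of lifts that underlies Theorem A and \cite{Bon}, and it allows us to replace $h$ by an area preserving diffeomorphism without creating new linking numbers.

The new step is to concentrate the invariant area near $\Or$. Differences of actions then converge to linking numbers divided by $q$, and the ambiguity of the action by the area of the sphere becomes the ambiguity of the linking number by $q$. The spectral invariants supply two actions whose difference stays away from the integers. The reading of action as a mean linking number is well known; see for instance \cite{HLS}.

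We begin with the symplectic estimate. It combines the usual energy-capacity argument (see \cite{Sch}, \cite{Us}) with the bound of Entov and Polterovich \cite{EP}, and we include the proof for completeness.

\begin{claim}\label{gap}
Suppose a smooth closed disk $D$ of $\Omega$-area $A$ is free for $\varphi_H^1$. Then
\[ A\le c_+(H)-c_-(H)\le 1-A. \]
\end{claim}
\begin{proof}(of Claim \ref{gap})
Fix $0<A'<A$. Identify $D$ with a round planar disk of area $A$ by an area preserving map, and let $s=\pi|z|^2$. Let $K$ be a smooth function of $s$ that equals $-A'$ near $s=0$, equals $0$ near $s=A$, and has derivative in $(0,1)$ between these two plateaus. Extend it by $0$ outside $D$. For $0<t\le1$ the only $1$-periodic orbits of $tK$ are its critical points, so $\Spec(tK)=\{0,-tA'\}+\Z$. Since $0<tA'<1$, properties (S1), (S2) and (S4) give $c_-(K)=-A'$.

The map $\varphi_H^1\circ\varphi_{tK}^1$ has no fixed point in $D$, because $D$ is free. Outside $D$ it has the same fixed points as $\varphi_H^1$, with the same trajectories and actions. So $\Spec(H\#tK)=\Spec(H)$ for all $t$. This set contains no interval, and therefore $c_\pm(H\#K)=c_\pm(H)$ by (S1) and (S2). Now (S3) reads
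\[ c_-(H)\le c_+(H)-A',\qquad c_+(H)\le c_-(H)-A'+1, \]
and we let $A'\to A$.
\end{proof}

\begin{proof}(of Theorem \ref{main2})
By the Lefschetz theorem $h$ has a fixed point, which we take to be $\infty$.

CASE I. Suppose first that $\mu=\mu_\Or$ for an orbit $\Or$ of least period $q>1$. Let $k\ge1$ be the number of points of $\Or$ in $U$. By \eqref{hom} we must find $a,b\in\Fix(h)$ with $\|L_h(a,b)/q\|\ge k/q$. This statement is invariant under conjugation, so we may assume that (T1)--(T4) hold.

\begin{claim}\label{lift}
For all $a,b\in\Fix(\phi)$ there are $a',b'\in\Fix(h)$ such that $L_h(a',b')=L_\phi(a,b)$.
\end{claim}
\begin{proof}(of Claim \ref{lift})
By additivity it suffices to take $a\ne\infty$ and find $a'$ with $L_h(a',\infty)=L_\phi(a,\infty)$. Let $\tau:P\to\Sp\setminus X$ be the universal covering. Choose $\tilde a\in\tau^{-1}(a)$ and let $\tilde\phi$ be the lift of $\phi$ that fixes $\tilde a$.

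We first check that $\tilde\phi$ fixes no other point and no cusp. Put $\Sigma=\R^2\setminus\bigcup\operatorname{int}\Delta_i$ and let $\tilde\Sigma$ be the component of $\tau^{-1}(\Sigma)$ containing $\tilde a$. It is $\tilde\phi$-invariant, and it is simply connected because each $\Delta_i$ meets $\Or$. Each component of $P\setminus\tilde\Sigma$ is bounded by a single line lying over some $\partial\Delta_i$. No $\Delta_i$ is invariant, so $\tilde\phi$ moves each such component off itself. Thus all fixed points and fixed cusps belong to $\tilde\Sigma$, and they lie over the complement of $V$. The inclusion $\Sigma\subset\Sp\setminus X_0$ is a homotopy equivalence, so it embeds $\tilde\Sigma$ in the universal cover of $\Sp\setminus X_0$. Over the complement of $V$ the map $\tilde\phi$ agrees with the lift of $\phi_0$ that fixes $\tilde a$. The assertion now follows from (T4).

Let $(h_t)_{0\le t\le1}$ be an isotopy relative to $X$ from $h_0=\phi$ to $h_1=h$, and lift it to $(\tilde h_t)$ with $\tilde h_0=\tilde\phi$. The set
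\[ F=\{(t,\tau(z)):\tilde h_t(z)=z\} \]
is open and closed in $\{(t,x)\in[0,1]\times(\Sp\setminus X):h_t(x)=x\}$. It stays away from $\Or$, since no point of $\Or$ is fixed. It also stays away from $\infty$. Indeed, a lift $\tilde h_t$ fixing a point over a sufficiently small neighborhood of $\infty$ would fix a cusp, and the action of $\tilde h_t$ on cusps does not depend on $t$. So $F$ is compact, and the fixed point index of its slice at time $t$ is constant. At $t=0$ the slice is $\{a\}$, of nonzero index. Hence $\tilde h_1$ fixes a point $\tilde a'$. Put $a'=\tau(\tilde a')$.

Let $\delta$ be the projection of a path from $\tilde a'$ to $\tilde a$, let $\sigma(t)=h_t(a)$, and let $\alpha$ be a path from $a$ to $\infty$ in $\Sp\setminus\Or$. Since $P$ is simply connected, $h(\delta)$ is homotopic to $\delta\sigma$ with fixed endpoints. The isotopy shows that $\sigma\, h(\alpha)$ is homotopic to $\phi(\alpha)$ in $\Sp\setminus\Or$. Therefore $h(\delta\alpha)-\delta\alpha$ is homologous to $\phi(\alpha)-\alpha$ in $\Sp\setminus\Or$, as required.
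\end{proof}

\begin{claim}\label{smooth}
There is a diffeomorphism $f$ of $\Sp$ preserving $\omega$ such that:
\begin{enumerate}
\item $f$ is isotopic to $h$ relative to $\Or$;
\item $f^q$ is the identity near $\Or$;
\item every value of $L_f$ is a value of $L_h$.
\end{enumerate}
\end{claim}
\begin{proof}(of Claim \ref{smooth})
Every motion of finitely many points in a disk is induced by a compactly supported Hamiltonian isotopy. So $\kappa$ is isotopic, relative to $\Or$ and to the complement of $V$, to an area preserving diffeomorphism $\kappa'$ supported in $V$. The homeomorphism $\phi'=\phi_0\circ\kappa'$ preserves area and has the same fixed points as $\phi$. Using paths that avoid $V$ we see that $L_{\phi'}=L_\phi$.

An area preserving homeomorphism of $\Sp$ is a uniform limit of area preserving diffeomorphisms \cite{Si}. Take such an approximation $f$ of $\phi'$, and correct it near $\Or$ so that $f=\phi'$ on $\Or$. The germ of $f^{-q}$ at a point $x\in\Or$ extends to an area preserving diffeomorphism supported in an arbitrarily small disk around $x$. Composing $f$ with it gives (2). All these changes are uniformly as small as we wish. If $f$ is close enough to $\phi'$, then (1) holds and every fixed point of $f$ is close to a point of the finite set $\Fix(\phi')$. So (3) follows from the stability of $L$ and Claim \ref{lift}.
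\end{proof}

The set $U$ need not be free for $f$. We restore freeness by a Hamiltonian isotopy that is stationary near $\Or$.

\begin{claim}\label{free}
There are a Hamiltonian $G$ on $(\Sp,\omega)$, with all the functions $G(t,\cdot)$ locally constant on a common neighborhood of $\Or$, and a smooth closed disk $D$ containing $U\cap\Or$ in its interior, such that $D$ is free for $f\circ\varphi_G^1$.
\end{claim}
\begin{proof}(of Claim \ref{free})
If $k=1$, take $G=0$ and a small disk. Otherwise let $\beta\subset U$ be a smooth arc that contains $U\cap\Or$ and has its endpoints in $\Or$. Then $\beta\cap h^{-1}(\beta)=\emptyset$, so the homeomorphism $\psi=f^{-1}\circ h$ satisfies $\psi(\beta)\cap f^{-1}(\beta)=\emptyset$. Since $\psi$ is isotopic to the identity relative to $\Or$, it can be uniformly approximated by the end $\psi_1$ of a smooth isotopy $(\psi_t)$ from the identity, compactly supported in $\Sp\setminus\Or$. We may thus assume $\psi_1(\beta)\cap f^{-1}(\beta)=\emptyset$.

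Let $\xi_t$ be the vector field of $(\psi_t)$. Define $G(t,\cdot)$ along the arc $\psi_t(\beta)$ by integrating the flux of $\xi_t$ across it, so that the Hamiltonian field of any extension differs from $\xi_t$ along the arc by a tangent vector. This function is locally constant near the points of $\Or$. Extend it smoothly to $[0,1]\times\Sp$, keeping it locally constant in space near $\Or$. Both fields vanish near the endpoints, so $\varphi_G^t(\beta)=\psi_t(\beta)$. Hence $\beta$ is free for $f\circ\varphi_G^1$, and so is a thin disk $D$ around $\beta$.
\end{proof}

We now concentrate the area. Choose a smooth closed disk $B_0$ around a point of $\Or$, put $B_i=f^i(B_0)$ for $0\le i<q$, and let $B=\bigcup B_i$. Take $B_0$ so small that $f^q$ is the identity on it, the $B_i$ are pairwise disjoint, each $G(t,\cdot)$ is constant on each $B_i$, and the $k$ disks around $U\cap\Or$ lie in $D$. Transporting a bump form on $B_0$ by the iterates of $f$ gives an $f$-invariant smooth $2$-form $\nu\ge0$, supported in $B$, with mass $1/q$ in each $B_i$. For $0<\varepsilon<1$ put
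\[ \Omega_\varepsilon=(1-\varepsilon)\nu+\varepsilon\omega . \]
This is an $f$-invariant area form of total area $1$, for which $D$ has area at least $(1-\varepsilon)k/q$. Below, $C_1$ and $C_2$ are constants independent of $\varepsilon$.

Let $H_\varepsilon$ generate $f$ with respect to $\Omega_\varepsilon$. The isotopy $\varphi_G^t$ is stationary on $B$, and $\Omega_\varepsilon=\varepsilon\omega$ outside $B$. So with respect to $\Omega_\varepsilon$ the same isotopy is generated by $\varepsilon G$. Claim \ref{gap} applies to $H_\varepsilon\#\varepsilon G$ and $D$, and this Hamiltonian differs from $H_\varepsilon$ by at most $\varepsilon\max|G|$. By (S2),
\[ \frac kq-C_1\varepsilon\ \le\ c_+(H_\varepsilon)-c_-(H_\varepsilon)\ \le\ 1-\frac kq+C_1\varepsilon . \]
By (S1) and \eqref{flux}, $f$ has fixed points $a_\varepsilon,b_\varepsilon$ such that
\begin{equation}\label{lower}
\Big\|\int_\Gamma\Omega_\varepsilon\Big\|\ge\frac kq-C_1\varepsilon ,
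\end{equation}
where $\partial\Gamma=f(\alpha)-\alpha$ and $\alpha$ is any smooth path from $a_\varepsilon$ to $b_\varepsilon$.

The fixed points of $f$ lie outside $B$, so we may choose $\alpha$ in $\Sp\setminus B$ with spherical length bounded independently of $\varepsilon$. Then $f(\alpha)$ also avoids $B$ and has bounded length. The multiplicity of $\Gamma$ is constant on each $B_i$, and so $\int_\Gamma\nu=L_f(a_\varepsilon,b_\varepsilon)/q$ modulo $1$. Since $\omega$ and $\nu$ have the same integral, $\omega-\nu=d\eta$ for a smooth $1$-form $\eta$. Thus
\[ \int_\Gamma\Omega_\varepsilon=\int_\Gamma\nu+\varepsilon\int_{f(\alpha)-\alpha}\eta , \]
and the last integral is bounded. By \eqref{lower},
\[ \big\|L_f(a_\varepsilon,b_\varepsilon)/q\big\|\ge\frac kq-C_2\varepsilon . \]
The left side is a multiple of $1/q$, so it is at least $k/q$ when $\varepsilon$ is small. Claim \ref{smooth}(3) completes CASE I.

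CASE II. Now suppose that $\mu$ is not carried by a periodic orbit, and let $M$ be its support. Choose a nonperiodic recurrent point $x\in M$ whose forward orbit is equidistributed for $\mu$, and times $n_j\to\infty$ with $h^{n_j}(x)\to x$. There are homeomorphisms $\pi_j$, supported in disks shrinking to $x$, that send $h^{n_j}(x)$ to $x$ and fix $h(x),\dots,h^{n_j-1}(x)$. Then
\[ \Or_j=\{x,h(x),\dots,h^{n_j-1}(x)\}\subseteq M \]
is a periodic orbit of $h_j=\pi_j\circ h$. The uniform measures $\mu_j$ on $\Or_j$ converge to $\mu$, and $h_j\to h$ uniformly. For large $j$ we have $\Fix(h_j)=\Fix(h)$, because the support of $\pi_j$ lies in a free disk.

Exhaust $U$ by connected open sets with compact closure in $U$. Each of them is free for $h_j$ when $j$ is large. A diagonal choice therefore gives connected open sets $U_j$, free for $h_j$, with $\liminf\mu_j(U_j)\ge\mu(U)$. By CASE I there are $a_j,b_j\in\Fix(h)$ with
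\[ \|\rho_j(\mu_j;a_j,b_j)\|\ge\mu_j(U_j), \]
where $\rho_j$ denotes the rotation number for $h_j$. Pass to a subsequence along which $a_j\to a$ and $b_j\to b$. For large $j$ a short path from $a_j$ to $a$, together with its image under $h_j$, lies in a disk disjoint from $M$. Hence $L_{h_j}(a_j,a)=0$, and likewise $L_{h_j}(b_j,b)=0$. So we may replace $(a_j,b_j)$ by $(a,b)$, and in particular $a\ne b$. In the annulus $\Sp\setminus\{a,b\}$ the displacements of suitable lifts of $h_j$ converge uniformly on $M$ to that of a lift of $h$. Consequently $\rho_j(\mu_j;a,b)\to\rho(\mu;a,b)$, and the theorem follows.
\end{proof}

\begin{proof}(of Theorem \ref{main1})
Extend $h$ to $\Sp$ by $h(\infty)=\infty$, and apply Theorem \ref{main2} to $\mu_\Or$ and a small disk around a point of $\Or$. We get fixed points with $\rho(\mu_\Or;a,b)\ne0$. By \eqref{add} one of them, say $a$, satisfies $\rho(\mu_\Or;a,\infty)\ne0$. Then $a\in\R^2$, and this rotation number is the linking number of $\Or$ and $a$ divided by $q$.
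\end{proof}

\begin{proof}(of Corollary \ref{main3})
Let $\mu$ be an ergodic measure on $M$. As in the previous proof, there is a fixed point $a\in\R^2$ with $\rho(\mu;a,\infty)\ne0$. Suppose a lift $\tilde h$ has a bounded half-orbit over $M$. The projected half-orbit is dense in $M$, so the Birkhoff sums of the displacement of $\tilde h$ are uniformly bounded on $M$. Then the displacement has integral $0$, a contradiction. This proves (1).

For (2) we argue as in \cite{Bo}. If $a\notin C$, then $a$ is not in the acyclic continuum $Y=h^{-1}(C)\cup C$. So $Y$ has a disk neighborhood missing $a$, and it lifts to a homeomorphic copy $\tilde Y$. Let $\tilde M\subseteq\tilde C\subseteq\tilde Y$ be the copies of $M$ and $C$. Choose the lift $\tilde h$ for which $\tilde h^{-1}(\tilde C)\subseteq\tilde Y$. Then $\tilde h^{-1}(\tilde M)$ lies in $\tilde Y$ and over $M$, hence in $\tilde M$. This contradicts (1).
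\end{proof}

\begin{proof}(of Corollary \ref{main4})
Since $q$ is odd, $\Or$ is an orbit of least period $q$ of $h=g^2$. Write $L=L_h$. The map $g$ commutes with $h$, preserves $\Or$ and changes the sign of winding numbers. So $L(g(a),g(b))=-L(a,b)$ for all $a,b\in\Fix(h)$, and by additivity
\[ L(a,g(a))=L(a,b)+L(b,g(b))+L(g(b),g(a))=2L(a,b)+L(b,g(b)). \]
By Theorem \ref{main2} we can choose $a,b$ with $L(a,b)\ne0$. Then $2L(a,b)\ne0$, as $q$ is odd. So for one of the two points, say $a$, we have $L(a,g(a))\ne0$. In particular $g(a)\ne a$, and \eqref{hom} gives the conclusion.
\end{proof}

\section{Examples}
We show that the bound in Theorem \ref{main2} cannot be improved, that the linking number in Theorem \ref{main1} cannot be required to be prime to $q$, and that a fixed point as in Theorem B need not answer Franks' question.

\begin{example}
For every $A\in(0,1/2]$ there are $h$, $\mu$ and $U$ as in Theorem \ref{main2} such that $\mu(U)=A$ and $\|\rho(\mu;a,b)\|=A$ for the only two fixed points $a,b$.
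\end{example}
\begin{proof}
Let $h(z)=e^{2\pi iA}z$ and let $\mu$ be an ergodic measure on the unit circle. An open sector of angle $2\pi A$ is connected and free. It has measure $A$ if its sides carry no mass.
\end{proof}

\begin{example}
There is an orientation preserving planar homeomorphism with an orbit of least period $4$ and a unique fixed point, whose linking number is $2$.
\end{example}
\begin{proof}
Let $\kappa$ be a homeomorphism supported in $\{|z-1|\le1/2\}$ with $\kappa(z)=2-z$ for $|z-1|\le1/4$, and put $h(z)=-\kappa(z)$. The only fixed point is $0$, and $9/8$, $-7/8$, $7/8$, $-9/8$ is an orbit. A suitable lift has displacement $1/2$ at each of these four points.
\end{proof}

\begin{example}\label{twist}
For every $q>1$ there are $(h_t)$, $\Or$ and $a$ as in Theorem B such that the winding number is $q$, and so the linking number is $0$.
\end{example}
\begin{proof}
Take $h_t(z)=ze^{2\pi it|z|}$, $x=1/q$ and $a=1$. The loop $h_t(x)-h_t(a)=\frac1qe^{2\pi it/q}-e^{2\pi it}$, $0\le t\le q$, winds $q$ times about $0$.
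\end{proof}

The proof of Corollary \ref{main4} uses twice that the period is odd, while Bonino's theorem has no such restriction. This leaves the following.
\vspace{0.2cm}

\noindent
{\bfseries Question.} {\itshape Does Corollary \ref{main4} hold for orbits of even period $q\ge4$?}

\end{document}
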